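\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\red}{\mathrm{red}}

\title{Compact leaves with abelian holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

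\begin{abstract}
We prove that a codimension one foliation on a complex projective manifold which has a compact leaf with formally linearizable holonomy is defined by a closed rational $1$-form on a generically finite cover, and that this holonomy is analytically linearizable. This settles the case of abelian holonomy left open by Claudon, Loray, Pereira and Touzet.
\end{abstract}

\maketitle

\section{Introduction}

The holonomy group of a leaf describes a foliation near that leaf. When the foliation is algebraic and the leaf is compact, one expects this group to govern the whole foliation. The first instance is classical. If a compact leaf of a codimension one foliation on a projective manifold has finite holonomy, then the nearby leaves are compact, and the theorem of Darboux and Jouanolou \cite{Jou} gives a rational first integral.

After finite groups come abelian groups, and the expected substitute for a first integral is a closed rational $1$-form defining the foliation. Results of this type for invariant curves in the projective plane, such as those of Camacho, Lins Neto and Sad \cite{CLS}, are obtained by constructing the form near the curve and extending it to the complement, which is Stein. A compact leaf $Y$, that is, an invariant hypersurface containing no singular point of the foliation, is harder to deal with. Its normal bundle $N_Y$ is flat, so it provides no positivity.

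Neighbourhoods of curves with flat normal bundle were studied by Arnold \cite{Arn} and Ueda \cite{Ued}. For the global geometry of such divisors see Neeman \cite{Nee}, Totaro \cite{Tot} and Pereira \cite{Per}, and for foliations which are regular along a curve see Sad \cite{Sad}. The systematic study of compact leaves is due to Claudon, Loray, Pereira and Touzet \cite{CLPT}. One of the problems they pose is to describe the foliations having a compact leaf with abelian holonomy. They prove that, if this holonomy is \emph{not} formally linearizable, then the foliation is defined by a closed rational $1$-form on a generically finite cover \cite[Theorem B]{CLPT}. In that situation $N_Y$ is a torsion line bundle. The formally linearizable case, which includes every abelian holonomy with $N_Y$ of infinite order, remained open.

That case presents two difficulties. One has a formal closed $1$-form along $Y$, but small divisors could make it diverge. Moreover, a convergent form need not extend. For instance, on the blowup of $\PP^2$ at nine suitable points, a neighbourhood of the anticanonical curve carries closed logarithmic $1$-forms \cite{Arn,Bru} which are not algebraic.

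\emph{Our \textbf{main result} is Theorem \ref{main}. It states that, if a codimension one foliation on a complex projective manifold has a compact leaf $Y$ with formally linearizable holonomy, then the holonomy is analytically linearizable and the foliation is defined by a closed rational $1$-form on a generically finite cover. When $N_Y$ is not torsion, a cover of degree at most two is enough. No arithmetic condition is imposed on the multipliers. Together with \cite[Theorem B]{CLPT}, this gives the expected answer for every compact leaf with abelian holonomy (Corollary \ref{abelian}).}

We do not address the companion problem of \cite{CLPT} on solvable non-abelian holonomy.

Section \ref{prelim} collects the tools we need. The main one belongs to characteristic $p$. If a foliation on a surface is given by a vector field $v$ and by a $1$-form $\omega$, and $s=\omega(v^p)$ is not zero, then $\omega/s$ is closed \cite{CLLPT}. The divisor of $s$ is the $p$-divisor studied in \cite{Men}. Its degree grows linearly with $p$ so, in general, these closed forms have no counterpart in characteristic zero.

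Section \ref{core} contains the proof. The essential case is that of a surface with $N_Y$ of infinite order. In Subsection \ref{modp} we find, for any $n$, a prime $p$ modulo which the formal closed form survives up to order $pn$ along $Y$. Since $pn$ is much larger than the degree of the $p$-divisor, the components of that divisor other than $Y$ whose multiplicity is prime to $p$ cannot meet $Y$ (Proposition \ref{disjoint}). In Subsection \ref{lift} we bound the degree of these components with the Hodge index theorem, and this allows us to return to characteristic zero. Here we work in the orthogonal of an isotropic nef class, which contains both the normal bundle of the foliation and the relevant invariant curves; the same kind of orthogonality is used for pencils in \cite{GMP}. Subsection \ref{final} treats torsion normal bundles and higher dimensions, and it ends with our results.

Section \ref{examples} gives examples showing that neither the double cover nor the hypotheses on the leaf and on the ambient manifold can be dropped.

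\section{Preliminaries}\label{prelim}

We fix our terminology and prove some auxiliary facts. We use additive notation for divisor classes, $\sim$ and $\equiv$ stand for linear and numerical equivalence, and $mY$ also denotes the subscheme defined by the $m$th power of the ideal of a hypersurface $Y$.

\subsection{Compact leaves and integrating factors}

A codimension one \emph{foliation} $\F$ on a complex projective manifold $X$ is given by a line bundle $N$ and an integrable section $\omega$ of $\Omega^1_X\otimes N$ whose zero set has codimension at least two. A \emph{compact leaf} of $\F$ is a smooth connected hypersurface $Y$ which contains no zero of $\omega$ and on which $\omega$ pulls back to zero. The form $\omega$ identifies $N|_Y$ with $N_Y=\OO_Y(Y)$.

The \emph{holonomy} of $Y$ is a group of germs of biholomorphisms of $(\C,0)$, image of $\pi_1(Y)$. Its linear part is the monodromy of a flat connection on $N_Y$, the \emph{Bott connection}. In particular $N_Y$ is numerically trivial. Recall that numerically trivial line bundles on a projective manifold correspond bijectively to unitary characters of its fundamental group. The holonomy is \emph{formally} (respectively, \emph{analytically}) \emph{linearizable} if one formal (respectively, convergent) change of coordinate makes all its elements linear.

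\begin{definition}
A \emph{formal} (respectively, \emph{convergent}) \emph{integrating factor} along $Y$ is a section $h$ of $N$ on the formal completion of $X$ along $Y$ (respectively, on a connected neighbourhood of $Y$) which generates $N(-Y)$ and such that $\omega/h$ is closed. A convergent integrating factor is \emph{algebraic} if its quotient by a non-zero rational section of $N$ is algebraic over $\C(X)$.
\end{definition}

The holonomy is formally (respectively, analytically) linearizable if and only if there is a formal (respectively, convergent) integrating factor. Indeed, a linearizing coordinate gives local first integrals $t_i$, which are equations of $Y$ and have constant quotients $t_i/t_j$, and one defines $h$ by $\omega/h=dt_i/t_i$. Conversely, $\omega/h$ has a constant residue $\lambda\neq0$ along $Y$, and $\exp(\lambda^{-1}\int\omega/h)$ is a linearizing coordinate. By GAGA, a formal integrating factor is an algebraic section of $N$ on each scheme $mY$.

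\subsection{Foliations on surfaces}\label{surf}

In this subsection $S$ is a smooth projective surface over an algebraically closed field of any characteristic. We consider a section $\omega$ of $\Omega^1_S\otimes N$ whose zero scheme has finite length $\ell$, and a compact leaf $Y$, defined as above, such that $Y^2=0$. We write $I$ for the ideal sheaf of $Y$.

Locally $\omega=\iota_v\Omega$, where $v$ is a vector field and $\Omega$ is a nowhere vanishing $2$-form. The fields $v$ generate the dual of the line bundle $K_\F=K_S+N$. A curve with reduced local equation $f$ is \emph{invariant} if $v(f)\in(f)$. Set $d\omega=\delta\,\Omega$. For a section $h$ of $N$, written in the same local frame as $\omega$, we have
\[
dh\wedge\omega-h\,d\omega=(v(h)-\delta h)\,\Omega .
\]
A change of frame multiplies the left hand side by a unit. Thus $\nabla h=v(h)-\delta h$ defines an operator $N\to N\otimes K_\F$, which vanishes on $h\neq 0$ exactly when $\omega/h$ is closed. It respects the powers of $I$. A section of $N$, or of a quotient $I^iN/I^jN$, is called \emph{flat} if $\nabla$ kills it.

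At a point of $Y$ we can choose regular parameters $x,y$ and frames such that $I=(y)$ and
\begin{equation}\label{local}
v=\partial_x+ya\,\partial_y,\qquad \omega=dy-ya\,dx,\qquad \delta=a+y\,\partial_ya,
\end{equation}
for some regular function $a$. Then
\begin{equation}\label{graded}
\nabla(y^{j+1}g)=y^{j+1}(\partial_xg+jag)\mod y^{j+2}.
\end{equation}
Hence $\nabla$ induces on $I^{j+1}N/I^{j+2}N=N_Y^{-j}$ the connection $\partial_x+ja_0$, where $a_0=a|_Y$. It is the $(-j)$th power of the Bott connection and, for $j=0$, it is the trivial connection on $\OO_Y$.

\begin{lemma}\label{unique}
Over $\C$, if the linear part of the holonomy is infinite, then any two formal integrating factors are proportional.
\end{lemma}

\begin{proof}
Both restrict to non-zero constants in $IN/I^2N=\OO_Y$, which we may assume equal. If their difference were not zero, its leading term would be a non-zero flat section of $N_Y^{-j}$ for some $j\geq1$, and the monodromy of the Bott connection would be finite.
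\end{proof}

Let $Y^\perp$ be the space of real numerical classes orthogonal to $Y$. It contains $N$, because $N\cdot Y=Y^2=0$. By the Hodge index theorem, $\|D\|=\sqrt{-D^2}$ is a seminorm on $Y^\perp$ which vanishes exactly on the multiples of $Y$.

\begin{lemma}\label{norm}
Every invariant integral curve $D$ disjoint from $Y$ satisfies $\|D\|\leq\|N\|+\sqrt{\ell}$.
\end{lemma}

\begin{proof}
Consider the maps $T_S|_D\to N|_D$ and $T_S|_D\to\OO_D(D)$ given by $\omega$ and by the differentials of the local equations of $D$. They are non-zero and have the same kernel at the generic point. Their targets are torsion free, so they have the same kernel and their images are isomorphic. The first image has colength at most $\ell$. Comparing Euler characteristics, we get $D^2\geq N\cdot D-\ell$. Therefore $\|D\|^2\leq\|N\|\,\|D\|+\ell$, and the result follows.
\end{proof}

\subsection{The $p$-divisor}\label{pdiv}

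Keep the notation of Subsection \ref{surf} and assume that the characteristic is $p>0$. Then $v^p$ is a vector field, and $(gv)^p-g^pv^p$ is a multiple of $v$ for any function $g$. Hence the local functions $\omega(v^p)$ define a section
\[
s\in H^0(S,K_\F^{\,p}\otimes N).
\]
Since $s=\Omega(v,v^p)$ and $[v,v^p]=0$, taking the Lie derivative along $v$ gives
\begin{equation}\label{sflat}
v(s)=\delta s.
\end{equation}
See \cite{CLLPT,Men} for these facts.

By Jacobson's formula, the operator $(\partial_x+ja_0)^p$ on $\OO_Y$ is multiplication by $j\psi$, where $\psi=a_0^p+\partial_x^{p-1}a_0$. Up to sign, $\psi$ is the \emph{$p$-curvature} of the Bott connection.

\begin{lemma}\label{pfacts}
Assume that the $p$-curvature of the Bott connection is not zero.
\begin{itemize}
\item[(a)] The section $s$ vanishes to order exactly one along $Y$. Thus we can write
\begin{equation}\label{decomp}
\dv(s)=Y+pB+R,\qquad R=\sum_i a_iD_i,\quad 0<a_i<p,
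\end{equation}
where $B$ is effective, the $D_i$ are distinct integral curves, and $Y$ is not a component of $B+R$.
\item[(b)] Each $D_i$ is invariant and $p$ divides $D_i\cdot Y$.
\item[(c)] If $N_Y^{-j}$ has a non-zero flat section, then $j=pi$ for an integer $i$ such that $N_Y^i$ is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
In the coordinates (\ref{local}) one has $v^p(x)=0$, so that
\begin{equation}\label{vp}
s=v^p(y)\quad\text{and}\quad v^p=s\,\partial_y.
\end{equation}
Moreover $v^p(y)/y$ restricts to $(\partial_x+a_0)^p(1)=\psi$ on $Y$. This proves (a).

Let $f_i$ be a local equation of $D_i$. By (\ref{sflat}), $a_iv(f_i)/f_i$ has no pole along $D_i$, so $D_i$ is invariant. Restricting $v(f_i)\in(f_i)$ to $Y$, we see that $f_i|_Y$ divides its own derivative. Then all its vanishing orders are multiples of $p$, which proves (b).

Finally, a flat section of $N_Y^{-j}$ is killed by $j\psi$, so $j=pi$. In the frames $y^{pi}$ its coefficients have zero derivative, hence they are $p$th powers. Their $p$th roots define a non-zero section of $N_Y^{-i}$, and this line bundle has degree zero.
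\end{proof}

\subsection{Curves whose normal bundle has infinite order}

We go back to the complex numbers. The following facts do not involve foliations. They are variants of results of Neeman \cite{Nee} and Totaro \cite{Tot}.

\begin{lemma}\label{nontorsion}
Let $Y$ be a smooth connected curve on a smooth complex projective surface $S$. Assume that $Y^2=0$ and that $N_Y$ is not torsion.
\begin{itemize}
\item[(a)] The restriction $H^1(S,\C)\to H^1(Y,\C)$ is injective.
\item[(b)] There are no two disjoint non-zero effective divisors of square zero which are disjoint from $Y$. The classes of the integral curves disjoint from $Y$ are linearly independent; in particular, there are finitely many such curves.
\item[(c)] Let $P$ be a numerically trivial line bundle and $m\geq1$. If $P(mY)$ is trivial on $(m+1)Y$, then there is an effective divisor $D\equiv mY$ disjoint from $Y$.
\end{itemize}
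\end{lemma}

\begin{proof}
First, no non-constant morphism from $S$ to a projective variety contracts $Y$. Otherwise the pull-back of an ample class is nef and orthogonal to $Y$, so it has square zero and the image is a curve. By Zariski's lemma a multiple of $Y$ is a fibre of the Stein factorization, and then $N_Y$ is torsion.

The map from $S$ to the cokernel of $\operatorname{Alb}(Y)\to\operatorname{Alb}(S)$ contracts $Y$, so this cokernel is zero. This proves (a), and it shows that $\Pic^0(S)\to\Pic^0(Y)$ has finite kernel.

Two divisors $D_1,D_2$ as in (b) are numerically proportional to $Y$, so we may assume $D_1\equiv D_2$. The bundle $\OO_S(D_1-D_2)$ is trivial on $Y$, hence torsion. A function whose divisor is a positive multiple of $D_1-D_2$ defines a morphism to $\PP^1$ contracting $Y$, which is impossible. A linear relation among curves disjoint from $Y$ would give non-zero effective divisors $D_1\equiv D_2$ without common components. Then $0\geq D_1^2=D_1\cdot D_2\geq0$, and we are in the situation just excluded.

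To prove (c), let $\Sigma$ be the set of characters $\rho:\pi_1(S)\to\C^*$ such that $H^1(S,Y;\C_\rho)\neq0$. This group is dual to $H^3(S\setminus Y,\C_{\rho^{-1}})$. The cohomology jump loci of rank one local systems on a smooth quasi-projective variety are finite unions of torsion translates of subtori \cite{BW}. Hence the torsion characters in $\Sigma$ are Zariski dense in $\Sigma$. If $\rho$ is torsion, Part (a) applied to the corresponding \'etale cover shows that $H^1(S,\C_\rho)\to H^1(Y,\C_\rho)$ is injective. Thus the torsion characters in $\Sigma$ are trivial on $\pi_1(Y)$ and, by density, so are all the characters in $\Sigma$.

Since $P|_Y=N_Y^{-m}$ is not trivial, $H^0(Y,P)=0$ and the unitary character of $P$ is not in $\Sigma$. By the Hodge decomposition with unitary coefficients, $H^1(S,P)\to H^1(Y,P)$ is injective. Therefore $H^1(S,P(-Y))=0$. It follows that a generator of $P(mY)$ on $(m+1)Y$ lifts to a global section, and its divisor is the required $D$.
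\end{proof}

\section{Algebraicity of the integrating factor}\label{core}

In this section we prove our results, which are stated in Subsection \ref{final}. \emph{In Subsections \ref{modp} and \ref{lift}, $\F$ is a foliation on a smooth complex projective surface $S$, $Y$ is a compact leaf with formally linearizable holonomy, and $N_Y$ is not torsion.}

Let $E_1,\ldots,E_r$ be the integral curves disjoint from $Y$ and set $Z=E_1+\cdots+E_r$. Fix a very ample divisor $H$ such that $T_S(H)$ is globally generated; degrees are taken with respect to $H$. Fix also a number $c\geq1$ with $|H\cdot K_\F|+|H\cdot N|\leq c$. Finally, fix non-zero rational sections $h_0$ of $N$ and $k_0$ of $K_\F$, a finite affine cover $\{U_\alpha\}$ of $S$, and rational functions $g_\alpha$ such that $g_\alpha h_0$ generates $N(-Y)$ on $U_\alpha$.

\subsection{Reduction modulo $p$}\label{modp}

All the above data are defined over a finitely generated ring $A\subset\C$. A homomorphism $\sigma:A\to\overline{\mathbb F}_p$ produces a \emph{reduction} of them, for which we keep the same symbols. After inverting an element of $A$, we may assume the following for every reduction. It satisfies the hypotheses of Subsection \ref{surf}, with the same $\ell$. The curves $E_j$ are integral, distinct and disjoint from $Y$. The stated properties of $H$ and of the $g_\alpha h_0$ hold, and the intersection numbers are unchanged.

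We need two arithmetic results. The first one is N\'eron's specialization theorem: a non-torsion section of an abelian scheme over a variety defined over a number field remains non-torsion at a Zariski dense set of closed points (see \cite{Mas}). The second one is the rank one case of Grothendieck's conjecture, proved by the Chudnovskys \cite{Chu} (see also \cite{And,Bos}): a line bundle with connection on a smooth curve over a number field has finite monodromy if its $p$-curvature vanishes at all but finitely many primes.

\begin{lemma}\label{special}
For every $n\geq1$ and every non-zero $b\in A$, there is a homomorphism $\sigma:A\to\overline{\mathbb F}_p$, with $\sigma(b)\neq0$, whose reduction has the following properties.
\begin{itemize}
\item[(a)] The $p$-curvature of the Bott connection is not zero.
\item[(b)] The sheaf $IN/I^{pn+1}N$ is generated by a flat global section $h$.
\end{itemize}
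\end{lemma}

\begin{proof}
Choose a homomorphism from $A[1/b]$ to a number field under which $N_Y$ remains non-torsion. The specialized Bott connection has infinite monodromy, so its $p$-curvature is non-zero at infinitely many primes. Moreover, the order of $N_Y$ is larger than $n$ modulo all but finitely many primes. This gives $\sigma$ with $\sigma(b)\neq 0$, satisfying (a), and such that the reduction of $N_Y$ has order larger than $n$.

The sheaf $\mathcal Q=IN/I^{pn+1}N$ is flat over $A$. The formal integrating factor shows that the linear map
\[
\nabla:H^0(\mathcal Q)\longrightarrow H^0(\mathcal Q\otimes K_\F)
\]
has non-zero kernel over $\C$, hence over the fraction field of $A$. Take a discrete valuation ring of this field dominating the localization of $A$ at $\ker\sigma$. After multiplication by a power of a uniformizer, a non-zero element of the kernel extends over this ring and has non-zero restriction to the special fibre. The kernel commutes with field extensions, so the reduction of $\mathcal Q$ by $\sigma$ has a non-zero flat section $h$.

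By (\ref{graded}), the leading term of $h$ is a non-zero flat section of $N_Y^{-j}$ for some $0\leq j<pn$. Lemma \ref{pfacts}(c) forces $j=0$. Thus the leading term is a non-zero constant, and $h$ generates $\mathcal Q$.
\end{proof}

The next result is the key step. Notice that the divisor (\ref{decomp}) has degree at most $cp$.

\begin{proposition}\label{disjoint}
Let $n>2c^2+1$ and consider a reduction as in Lemma \ref{special}. With the notation of (\ref{decomp}):
\begin{itemize}
\item[(a)] $R$ is disjoint from $Y$.
\item[(b)] The line bundle $M=K_\F-B$ is trivial on $(n-1)Y$.
\end{itemize}
\end{proposition}

\begin{proof}
We work in the local ring of $S$ at a point of $Y$, with the coordinates (\ref{local}). Lift $h$ to this ring. Then $h$ is $y$ times a unit and $v(h)-\delta h\in I^{pn+1}$. The function $\phi=s/h$ is regular and not divisible by $y$. By (\ref{sflat}),
\[
v(\phi)=\varepsilon\phi,\qquad\text{where }\ \varepsilon=\delta-v(h)/h\in I^{pn}.
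\]
As $v$ preserves $I^{pn}$, iteration gives $v^p(\phi)=\varepsilon'\phi$ with $\varepsilon'\in I^{pn}$. On the other hand, (\ref{vp}) gives $v^p(\phi)=h\phi\,\partial_y\phi$. Hence $\partial_y\phi=\varepsilon'/h\in I^{pn-1}$. Since $\partial_x\phi=v(\phi)-ya\,\partial_y\phi$, we conclude that
\begin{equation}\label{dphi}
d\phi\in I^{pn-1}\Omega^1_S .
\end{equation}

Write $\phi=u\,b^p\prod_if_i^{a_i}$, where $u$ is a unit and $b$ and $f_i$ are local equations of $B$ and $D_i$. Set $f=\prod_if_i$. Then $d\phi=(\phi/f)\,\Theta$, where
\[
\Theta=f\,\frac{du}{u}+\sum_ia_i\,\frac{f}{f_i}\,df_i .
\]
The regular function $\phi/f$ is not divisible by $y$, so (\ref{dphi}) shows that $\Theta\in I^{pn-1}\Omega^1_S$. In addition, $\Theta$ and $a_i\,df$ agree modulo $f_i$.

Suppose that $D_i$ meets $Y$. The local differentials $df$ define a global section of $\Omega^1_S(R_\red)|_{D_i}$, which is non-zero because $R_\red$ is reduced. We have just seen that it is divisible by $y^{pn-1}$ at each point of $D_i\cap Y$. Contracting it with a general section of $T_S(H)$, we obtain a non-zero section of $\OO_{D_i}(R_\red+H-(pn-1)Y)$. The intersection number of two effective divisors is at most the product of their degrees, and $D_i\cdot Y\geq p$ by Lemma \ref{pfacts}(b). Therefore
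\[
(pn-1)\,p\leq(pn-1)\,Y\cdot D_i\leq(R_\red+H)\cdot D_i\leq c^2p^2+cp\leq2c^2p^2 .
\]
This contradicts the choice of $n$ and proves (a).

Now $\phi=ub^p$ at every point of $Y$. Another lift of $h$ multiplies $u$ by an element of $1+I^{pn}$. Thus the units $u$ define a generator of $M^p$ on $pnY$, written in frames which are $p$th powers of frames of $M$. By (\ref{dphi}), $du\in I^{p(n-1)}\Omega^1_S$. There is a unique expression
\[
u=\sum_{0\leq i,j<p}w_{ij}^p\,x^iy^j
\]
with the $w_{ij}$ in the local ring. The condition on $du$ implies that $w_{ij}\in I^{n-1}$ for $(i,j)\neq(0,0)$. So $u=w_{00}^p$ modulo $I^{p(n-1)}$, and this congruence determines $w_{00}$ modulo $I^{n-1}$. By this uniqueness the units $w_{00}$ glue to a generator of $M$ on $(n-1)Y$, which proves (b).
\end{proof}

\subsection{Back to characteristic zero}\label{lift}

Enumerate the non-zero elements $b_1,b_2,\ldots$ of $A$. For each $n>2c^2+1$, choose $\sigma_n:A\to\overline{\mathbb F}_{p_n}$ as in Lemma \ref{special}, with $b=b_1\cdots b_n$. Then $p_n\to\infty$. We denote by $S_n$, $s_n$, $B_n$, $R_n$ and $M_n$ the objects attached to $\sigma_n$. By (\ref{decomp}),
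\begin{equation}\label{class}
p_nM_n\sim R_n+Y-N .
\end{equation}

Fix a non-principal ultrafilter on the set of these integers $n$. The words \emph{almost all} and the limits below refer to it. The ultraproduct of the fields $\overline{\mathbb F}_{p_n}$ is algebraically closed, has the cardinality of the continuum and contains $A$. We can thus identify it with $\C$ as an $A$-algebra. For a scheme $W$ of finite type over $A$, any sequence of points of $W(\overline{\mathbb F}_{p_n})$ then defines a point of $W(\C)$, its \emph{limit}. By {\L}o\'s's theorem, the limit lies in a given constructible subset of $W$ if and only if almost all the terms do. This applies to sections of a fixed vector bundle and, through the Hilbert scheme, to effective divisors of bounded degree.

In particular, the divisors $B_n$ have degree at most $c$, so they have a limit $B$ on $S$. Set $M=K_\F-B$. By Proposition \ref{disjoint}(b), \emph{$M$ is trivial on $mY$ for every $m\geq1$.}

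\begin{proposition}\label{support}
For almost all $n$, the divisor $R_n$ is supported on $Z$.
\end{proposition}

\begin{proof}
Let $R_n'$ be the part of $R_n$ formed by the components which are not among the $E_j$. Reasoning by contradiction, assume that $R_n'\neq0$ for almost all $n$, and let $d_n$ be the least degree of a component of $R_n'$. Then $d_n\to\infty$. Otherwise, by Proposition \ref{disjoint}(a), a limit of these components would be an integral curve on $S$ disjoint from $Y$ and different from the $E_j$. We distinguish two cases.

\emph{Case 1: there is a non-zero effective divisor $D$ on $S$, disjoint from $Y$, with $D^2=0$.} Then $D$ is supported on $Z$, and we may assume $D\equiv mY$ for an integer $m\geq1$. On $S_n$ the class $D-mY$ has degree zero and square zero. It is therefore numerically trivial, hence torsion because the ground field is $\overline{\mathbb F}_{p_n}$. So there is a non-constant rational function $f$ on $S_n$ whose divisor is supported on $D+Y$. Extracting $p_n$th roots, we may assume that $df\neq0$. Then $v(f)\neq0$, since $v$ and $v^{p_n}$ are generically independent.

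A component of $R_n'$ is disjoint from $Y$, hence from $D$, so $f$ is constant on it. As this component is invariant, $v(f)$ vanishes on it. But $v(f)/f$ is a non-zero section of $K_\F+D+Y$. Thus $d_n\leq H\cdot(K_\F+D+Y)$, a contradiction.

\emph{Case 2: there is no such divisor.} Then the intersection matrix of the $E_j$ is negative definite. Indeed, if $D_1,D_2$ are effective, supported on $Z$ and without common components, then the three terms of $(D_1-D_2)^2=D_1^2+D_2^2-2D_1\cdot D_2$ are non-positive, and their sum vanishes only if $D_1=D_2=0$.

Both on $S$ and on $S_n$, let $\Pi$ be the orthogonal projection of numerical classes onto the orthogonal of $E_1,\ldots,E_r$. It fixes $Y$, preserves $Y^\perp$ and does not increase the seminorm. Equation (\ref{class}) gives $M_n\in Y^\perp$ and
\begin{equation}\label{proj}
p_n\,\Pi M_n\equiv\Pi R_n'+Y-\Pi N .
\end{equation}
The sum of the coefficients of $R_n'$ is at most $cp_n/d_n$. Hence, by Lemmas \ref{norm} and \ref{pfacts}(b),
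\[
\|\Pi M_n\|\leq\frac{c\,(\|N\|+\sqrt\ell)}{d_n}+\frac{\|N\|}{p_n}\longrightarrow0 .
\]
For almost all $n$, the intersection numbers of $M_n$ with itself, $H$, $Y$ and the $E_j$ are those of $M$. So $\|\Pi M\|=0$, that is, $\Pi M\equiv tY$ for some $t\in\Q$.

Suppose that $t>0$. Then $eM+E\equiv mY$ for some positive integers $e,m$ and some divisor $E$ supported on $Z$. The line bundle $P=eM+E-mY$ is numerically trivial, and $P(mY)$ is trivial on $(m+1)Y$. By Lemma \ref{nontorsion}(c) we would be in Case 1. Therefore $t\leq0$.

Finally, $\Pi H=H+\sum_je_jE_j$ with all $e_j\geq0$, because the inverse of the intersection matrix of the $E_j$ has non-positive entries. Using (\ref{proj}) we get, for almost all $n$,
\[
d_n\leq H\cdot R_n'\leq\Pi H\cdot R_n'=H\cdot\Pi R_n'=(p_nt-1)\,H\cdot Y+H\cdot\Pi N\leq H\cdot\Pi N .
\]
This is again a contradiction.
\end{proof}

\begin{proposition}\label{square}
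There is a convergent integrating factor $h$ along $Y$, and $h^2$ is a rational section of $N^2$.
\end{proposition}

\begin{proof}
Set $\omega_0=\omega/h_0$. On $S_n$ consider the rational function $f_n=s_n/(k_0^{p_n}h_0)$ and the form $\eta_n=df_n/f_n$. By (\ref{sflat}), $\omega_0/f_n$ is closed. Logarithmic differentiation kills $p_n$th powers. Hence, by (\ref{decomp}) and Proposition \ref{support}, the following holds for almost all $n$:
\[
d\eta_n=0,\qquad d\omega_0=\eta_n\wedge\omega_0,\qquad \eta_n-\frac{dg_\alpha}{g_\alpha}\in\Gamma(U_\alpha,\Omega^1(Z))\ \text{ for all }\alpha .
\]
In particular the $\eta_n$ are sections of a fixed vector bundle. Their limit is a rational $1$-form $\eta$ on $S$ with the same three properties.

Set $U=S\setminus Z$. Each local determination of $h=\exp(\int\eta)\,h_0$ on $U$ generates $N(-Y)$ and makes $\omega/h$ closed. Let $\rho:\pi_1(U)\to\C^*$ be the monodromy of $h$. By (\ref{graded}), $h$ restricts to a locally constant section of $IN/I^2N=\OO_Y$. So $\rho$ is trivial on $\pi_1(Y)$, and $h$ is a convergent integrating factor on a tubular neighbourhood of $Y$.

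The classes of the $E_j$ are linearly independent, so $H^1(U,\C)=H^1(S,\C)$. By Lemma \ref{nontorsion}(a), the image of $H_1(Y,\Z)$ has finite index in $H_1(U,\Z)$. Thus $\rho$ has finite order $e$. Take a smooth projective compactification of the connected \'etale cover of $U$ of degree $e$ defined by $\rho$. It contains $e$ disjoint copies of $Y$, each with normal bundle $N_Y$. By Lemma \ref{nontorsion}(b), $e\leq2$.

Therefore $h^2$ is single valued on $U$. It is meromorphic along $Z$, because the closed form $\eta$ has at most simple poles. Hence it is rational.
\end{proof}

\subsection{Closed rational forms for abelian holonomy}\label{final}

We first complete the case of surfaces. When the normal bundle is torsion, the result follows from classical theorems of Ueda, Andreotti and Deligne. Arguments of this kind appear in \cite{CLPT}, and we include the proof for completeness.

\begin{proposition}\label{torsion}
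Let $Y$ be a compact leaf of a foliation on a smooth complex projective surface $S$. Assume that its holonomy is infinite and formally linearizable and that $N_Y$ is torsion. Then there is an algebraic convergent integrating factor along $Y$.
\end{proposition}

\begin{proof}
The holonomy is isomorphic to its linear part. The latter is not unitary, since a unitary character defining a torsion line bundle has finite order. So some element of the holonomy has multiplier of modulus different from one. It is analytically linearizable by Koenigs' theorem, and the germs commuting with it are linear in the same coordinate. Thus there is a convergent integrating factor $h$.

Since $N_Y$ is torsion, by \cite[Theorems 1 and 3]{Ued} either $Y$ has a fundamental system of strongly pseudoconcave neighbourhoods, or a positive multiple of $Y$ is the divisor of a holomorphic function near $Y$. In the first case the meromorphic functions on such a neighbourhood form a field of transcendence degree two \cite{Andr}, so $h$ is algebraic.

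In the second case the nearby level curves of the function are compact and disjoint. Then $Y$ is the support of a fibre of a fibration $f:S\to C$ onto a curve \cite[Theorem 2.1]{Tot}. The section $h$ trivializes $N(-Y)$ over a disc $\Delta$ centred at $f(Y)$. So $f_*N(-Y)$ has rank one, and a non-zero rational section of it gives a rational section $h_1$ of $N$ with $h_1=(G\circ f)\,h$, where $G$ is meromorphic on $\Delta$.

The rational form $\omega/h_1$ restricts to a holomorphic form on the general fibre. This restriction is not zero, because the holonomy is infinite. Its cohomology class is a non-zero rational section $\xi$ of the de Rham bundle of $f$. As $\omega/h=(G\circ f)\,\omega/h_1$ is closed, $G\xi$ is flat for the Gauss--Manin connection. Hence $\xi$ spans a subconnection of rank one. It has regular singularities, and its monodromy is finite, because every rank one local subsystem of $R^1f_*\C$ over the smooth locus of $f$ has finite order \cite[Corollaire 4.2.8]{Del}. Therefore $G$ is algebraic, and so is $h$.
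\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $\F$ be a codimension one foliation on a complex projective manifold $X$, and let $Y$ be a compact leaf of $\F$ whose holonomy is formally linearizable. Then:
\begin{itemize}
\item[(a)] The holonomy of $Y$ is analytically linearizable.
\item[(b)] There are a projective manifold $X'$ and a generically finite surjective morphism $\pi:X'\to X$ such that $\pi^*\F$ is defined by a closed rational $1$-form.
\item[(c)] If $N_Y$ is not torsion, the square of an integrating factor along $Y$ is rational, and $\pi$ can be taken of degree at most two.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that the holonomy is finite. Then $N_Y$ is torsion and the holonomy is linearizable by averaging. A power of the linearizing coordinate is a first integral near $Y$ with compact levels. By \cite{Jou}, a foliation with infinitely many invariant hypersurfaces has a rational first integral $f$, and $df$ defines $\F$.

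Assume from now on that the holonomy is infinite. It suffices to find an algebraic convergent integrating factor $h$, with $h^2$ rational if $N_Y$ is not torsion. Indeed, if $h_0$ is a non-zero rational section of $N$, then $\omega/h$ is a closed rational form on a smooth projective model $X'$ of $\C(X)(h/h_0)$. For surfaces, $h$ is provided by Propositions \ref{square} and \ref{torsion}.

Let $d=\dim X\geq3$ and embed $X$ in a projective space. Call a two-dimensional linear section $S$ of $X$ \emph{good} if it is smooth and transverse to $Y$. In that case $Y\cap S$ is a compact leaf of the induced foliation, and $\pi_1(Y\cap S)\to\pi_1(Y)$ is onto by the Lefschetz theorem. So $Y\cap S$ and $Y$ have the same holonomy and, as one sees from the unitary characters, their normal bundles have the same order. By the case of surfaces, the holonomy of $Y$ is analytically linearizable, so there is a convergent integrating factor $h$ along $Y$. By Lemma \ref{unique}, its restriction to any good section is algebraic near $Y$, and it has rational square if $N_Y$ is not torsion.

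Fix $q\in Y$, choose $h_0$ generating $N$ at $q$ and set $g=h/h_0$. Take general affine linear coordinates $z_1,\ldots,z_d$ on $X$ centred at $q$. By Bertini's theorem, the linear sections obtained by giving small constant values to $d-2$ of these coordinates are good, and they meet $Y$ near $q$. Thus, near $q$, the holomorphic function $g$ is algebraic in each variable separately. Such a function is algebraic \cite[Chapter IX]{BM}.

Finally, suppose that $N_Y$ is not torsion, and consider the cover of $X$ with function field $\C(X)(g^2)$. Over a general good section it has a rational section, and it is irreducible by Bertini's theorem. Hence it has degree one, that is, $h^2$ is rational.
\end{proof}

By \cite[Theorem B]{CLPT}, Part (b) of Theorem \ref{main} holds when the holonomy of $Y$ is abelian and not formally linearizable. Combining both results we obtain the following one.

\begin{corollary}\label{abelian}
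A codimension one foliation on a complex projective manifold which has a compact leaf with abelian holonomy is defined by a closed rational $1$-form on a generically finite cover.
\end{corollary}

Theorem \ref{main} also restricts the hypersurfaces that can occur as leaves.

\begin{corollary}\label{obstruction}
Let $Y\subset X$ be a compact leaf with virtually abelian holonomy and non-torsion normal bundle. Then the holonomy is analytically linearizable. Moreover, there is a generically finite cover $X'\to X$ of degree at most two, trivial over a neighbourhood of $Y$, such that a positive power of $N_Y$ is the restriction of an element of $\Pic^0(X')$ to a copy of $Y$. In particular $b_1(X')>0$.
\end{corollary}

\begin{proof}
The linear part of the holonomy is infinite and finitely generated. So a normal abelian subgroup of finite index of the holonomy contains a germ $\varphi$ whose multiplier is not a root of unity. In a suitable formal coordinate $\varphi$ is linear, and then so is every germ commuting with it. Any conjugate of $\varphi$ in the holonomy commutes with $\varphi$ and has the same multiplier, so it equals $\varphi$. Hence the whole holonomy is linear in that coordinate, and Theorem \ref{main} applies.

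Let $X'$ be a resolution of the normalization of $X$ in $\C(X)(h/h_0)$ which does not modify the smooth locus. As $h$ is single valued near $Y$, the cover is trivial there. Let $Y'\subset X'$ be a copy of $Y$. The closed form $\omega/h$ has non-zero residue along $Y'$, and its other poles are disjoint from $Y'$. By the residue theorem, the class of $Y'$ in $H^2(X',\C)$ is a linear combination of the classes of those poles, and the coefficients can be taken rational. So there are $m\geq1$ and a divisor $E$ disjoint from $Y'$ such that $\OO_{X'}(mY'-E)\in\Pic^0(X')$. This bundle restricts to $N_Y^m$.
\end{proof}

\section{Examples}\label{examples}

We close with three examples on the scope of Theorem \ref{main}. The constructions are classical. The first one shows that the double cover in Part (c) may be necessary.

\begin{example}
Let $C=\C/\Lambda$ be an elliptic curve and $\rho:\Lambda\to\C^*$ a unitary character of infinite order. Let $S'$ be the quotient of $\C\times\PP^1$ by the action $(z,w)\mapsto(z+\lambda,\rho(\lambda)w)$ of $\Lambda$. The form $dw/w$ defines a foliation on this ruled surface. The curves $w=0$ and $w=\infty$ are compact leaves with linear holonomy and non-torsion normal bundle. The involution $(z,w)\mapsto(-z,1/w)$ exchanges them, so they give a single compact leaf on a resolution $S$ of the quotient. The foliation on $S'$ has no rational first integral, so the only closed rational forms defining it are the constant multiples of $dw/w$. The involution changes their sign. Hence the foliation on $S$ is not defined by a closed rational $1$-form.
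\end{example}

The second example shows that singular points on $Y$ cannot be allowed, even when $Y^2=0$.

\begin{example}
Consider the Riccati foliation on $\PP^1\times\PP^1$ attached to a Fuchsian system of rank two whose projective monodromy is Zariski dense in $\mathrm{PGL}_2(\C)$. Assume that the eigenvalues of one of the residues differ by an irrational number. The fibre over the corresponding pole is invariant and contains two singular points. Their complement is a leaf isomorphic to $\C^*$, whose holonomy is infinite cyclic and formally linearizable. Suppose that the foliation were defined by a closed rational form on a cover. The product of the conjugates of that form would restrict, on a general fibre, to a non-zero pluridifferential invariant under the monodromy. Its divisor would be supported on a non-empty finite invariant subset of $\PP^1$, which is impossible.
\end{example}

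The last example shows that Part (a) is not a local statement.

\begin{example}
Let $\varphi$ be a Cremer germ, that is, a germ of biholomorphism of $(\C,0)$ which is formally but not analytically linearizable. Following Ueda \cite{Ued}, suspend the commuting pair $(\varphi,\mathrm{id})$ over an elliptic curve. One gets a foliated complex surface with a compact leaf whose holonomy is generated by $\varphi$. The same can be done over a curve of any positive genus, using a surjection of its fundamental group onto $\Z$. By Theorem \ref{main}(a), none of these foliated neighbourhoods embeds in a foliated projective surface.
\end{example}

\end{document}
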